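\documentclass[12pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
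\numberwithin{equation}{section}

\title[Virtual lifting of $\ell$-modular representations]{Virtual lifting of $\ell$-modular representations of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a non-archimedean local field of residue characteristic $p$, $G$ the group of $F$-points of a connected reductive group, and $\ell\neq p$ a prime. We study whether an irreducible smooth $\mathbb F_\ell^{ac}$-representation $\sigma$ of $G$ is the reduction modulo $\ell$ of a virtual $\QQ_\ell^{ac}$-representation of finite length. With no assumption on $G$, $F$ or $\ell$, we prove that $\ell^a\sigma$ is such a reduction for some $a\geq 0$. We prove that $\sigma$ itself is one when $\ell$ is odd and good, and two conditions on the isogeny type of $G$ hold. This includes all odd $\ell$ for classical groups of any rank, and all $\ell\geq 7$ for groups without factors of type $A$. The main step is an analogue, for completed Hecke algebras, of Brauer's theorem on the Cartan matrix.
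\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} Let $F$ be a non-archimedean local field, of any characteristic, whose residue field has $q$ elements and characteristic $p$. Let $\underline G$ be a connected reductive $F$-group, $G=\underline G(F)$, and $\ell\ne p$ a prime. Put $k=\mathbb F_\ell^{ac}$. We write $\Gr_k(G)$ for the Grothendieck group of smooth $k$-representations of finite length, and $\Gr^{int}(G)$ for that of the integral $\QQ_\ell^{ac}$-representations of finite length. Reduction modulo $\ell$ is a homomorphism
$$r_\ell:\Gr^{int}(G)\to \Gr_k(G).$$

For a finite group, $r_\ell$ is surjective by a theorem of Brauer \cite[Theorem 33]{Se77}. Surjectivity for $GL_n(F)$ follows from Vign\'eras's classification, and Dat used it to construct a modular Jacquet--Langlands correspondence \cite{Da12}. M\'\i nguez and S\'echerre proved it for the inner forms $GL_m(D)$ \cite{MS14a}. Henniart and Vign\'eras proved it for $SL_2(F)$ \cite{HV24}. In \cite{HV23} and \cite{HV24} it is the tool which carries germ expansions over to characteristic $\ell$, and the introduction of \cite{HV24} points out that the question is open for general $G$. Lifting for classical groups at banal primes is studied in \cite{Dr26}.

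The results for $GL_m(D)$ and $SL_2(F)$ rest on a classification of the irreducible $k$-representations. Our first theorem uses none.

\begin{theorem}[Theorem \ref{th:A}]\label{A}
For every $G$ and every $\ell\neq p$, each element of the cokernel of $r_\ell$ is killed by a power of $\ell$.
\end{theorem}

Write $\underline G_{der}$, $\underline G_{sc}$, $\underline G_{ad}$ for the derived, simply connected and adjoint groups, and consider the following conditions.
\begin{enumerate}
\item[(H1)] $\ell$ is odd and good for the relative root system of $\underline G$.
\item[(H2)] $\ell$ does not divide the degree of $\underline G_{sc}\to\underline G_{der}$.
\item[(H3)] The cokernel of $G\to \underline G_{ad}(F)$ has no element of order $\ell$.
\end{enumerate}

\begin{theorem}[\S\ref{ss:end}]\label{B}
Under (H1), (H2) and (H3), the map $r_\ell$ is surjective.
\end{theorem}

\begin{corollary}
For any $F$ and any $\ell\neq p$, the map $r_\ell$ is surjective in the following cases:

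1) $G$ is a symplectic, special orthogonal or unitary group, or an inner form of one, and $\ell\neq2$;

2) $G$ has type $G_2$, $F_4$, $E_6$ or $E_7$, and $\ell\geq5$;

3) $G$ has no factor of type $A$, and $\ell\geq 7$.
\end{corollary}

These bounds depend neither on the rank nor on $q$, and $p$ is arbitrary. When one of the conditions fails, in particular when $\ell=2$, we do not determine the $\ell$-group left by Theorem \ref{A}.

\subsection{} Brauer's proof tensors a representation with induced ones. For a non-compact group that destroys finite length, so we proceed differently. We complete a Hecke algebra of $G$ at a maximal ideal of its centre containing $\ell$, and we prove one theorem on each fibre of the completed algebra. On the special fibre we obtain the following result. For a finite group, it says that the determinant of the Cartan matrix is a power of $\ell$.

\begin{theorem}[Corollary \ref{cor:cartan}]\label{C}
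Let $\sigma$ be an absolutely simple module of the completed Hecke algebra modulo $\ell$, and $s\neq \ell$ a prime. The function $Q\mapsto\dim\Hom(Q,\sigma)$ on finitely generated projective modules extends to an additive $\ZZ_s$-valued function on all finitely generated modules.
\end{theorem}

We prove it in Sections \ref{S3} and \ref{S4}, by showing that a certain map between $K$-theory spectra of singularity categories is both an equivalence and zero. In Section \ref{S5} we show that every additive $\ZZ_s$-valued function on the generic fibre is given by finite length representations. Theorem \ref{A} follows in Section \ref{S6}. Section \ref{S7} removes the power of $\ell$, using the Euler--Poincar\'e pairing.

The finiteness theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM24} is used throughout. Section \ref{S3} adapts ideas of Dat \cite{Da05}. The vector bundles of Section \ref{S5} are modelled on the asymptotic algebra of Braverman and Kazhdan \cite{BrK18}; see \cite{BKK23} for the Iwahori case. The projector of Section \ref{S7} is a variant, with smaller denominators, of the operator of Bernstein, Deligne and Kazhdan \cite{BDK86}.

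\section{Generalities}

\subsection{}\label{ss:not} All representations are smooth. We fix an isomorphism $\QQ_\ell^{ac}\simeq\CC$, hence a square root of $q$, and we denote both fields by $\CC$.

We fix a minimal parabolic subgroup of $G$ with Levi subgroup $M_0$, and write $W$ for the relative Weyl group. For a Levi subgroup $M\supset M_0$, let $M^1$ be the subgroup generated by the compact subgroups, and $A_M$ the maximal split central torus. Let $\Lambda_M\subset A_M$ be the lattice of values of the cocharacters of $A_M$ at a fixed uniformizer. The real space $\fa_M^*=X^*(A_M)\otimes\mathbb R$ is viewed in $\fa_{M_0}^*$, which carries a $W$-invariant scalar product. The normalized parabolic functors are $i_P$ and $r_P$, and $\bar P$ is opposite to $P$.

Let $R$ be a noetherian $\ZZ_\ell[\sqrt q]$-algebra. We use the following results of \cite[\S1]{DHKM24}.
\begin{enumerate}
\item[(a)] If $V$ is a finitely generated $RG$-module, the image of the Bernstein centre in $\End V$ is a finitely generated $R$-algebra. For every compact open subgroup $U$, the module $V^U$ is finite over it.
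\item[(b)] The functor $r_{\bar P}$ is right adjoint to $i_P$. Both $i_P$ and $r_P$ preserve projectivity, finite generation and admissibility. Hence they commute with $r_\ell$.
\item[(c)] An irreducible $\CC$-representation is integral if and only if its cuspidal support is.
\end{enumerate}

\subsection{} Fix an integer $n\geq1$. For a facet $\cF$ of the reduced building, let $G_\cF$ be its stabilizer, $\epsilon_\cF$ its orientation character, and $U_\cF$ the open normal pro-$p$ subgroup of $G_\cF$ of level $n$ defined in \cite{SS97}. Let $\cR_R$ be the category of $RG$-modules generated by their $U_x$-fixed vectors, $x$ running over the vertices. By \cite[Theorems 2.4, 3.1]{MeS10} it is a Serre subcategory, and each $V\in\cR_R$ has a finite functorial resolution with terms
\begin{equation}\label{eq:res}
C_i(V)=\bigoplus_{\dim \cF=i}\ind_{G_\cF}^G(V^{U_\cF}\otimes\epsilon_\cF).
\end{equation}
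Sums over facets are always taken modulo $G$. A given representation of finite length lies in $\cR$ for $n$ large.

The module $\bigoplus_x\ind_{U_x}^GR$ is a projective generator of $\cR_R$. So $V\mapsto V^\flat=\bigoplus_xV^{U_x}$ identifies $\cR_R$ with the category of modules over an algebra $\cH_R$, which is isomorphic to its opposite. By (a), $\cH_R$ is finite over its centre $Z_R$, and $Z_R$ is a finitely generated $R$-algebra. We write $\theta_\pi$ for the character by which $Z$ acts on an irreducible $\pi\in\cR$. Again by (a), an irreducible $\pi\in\cR_\CC$ is integral if and only if $\theta_\pi$ takes integral values on $Z_{\ZZ_\ell}$.

Extension groups over $\cH_R$ and over $G$ agree. Over a field, the finite length objects of $\cR$ form a direct factor of the category of finite length representations (use the projective generator, and contragredients). The category $\cR_\CC$ is a finite sum of Bernstein blocks \cite[3.6]{BuK98}. Over a field of characteristic $0$, the algebra $\cH$ has finite global dimension.

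We write $G_0$ for the Grothendieck group of finitely generated modules.

\section{Representations with transcendental exponents}\label{S3}

In this section $k\subset L\subset\Omega$ are algebraically closed fields, and representations are over $\Omega$. Every irreducible cuspidal representation is the twist $\tau\psi$ of one defined over $L$ by an unramified character $\psi$ \cite[II.4.9]{V96}.

\begin{lemma}\label{le:int}
Let $\tau$ be an irreducible cuspidal representation of $M$ defined over $L$, and $\pi\in\cR_\Omega$ a constituent of $i_P(\tau\psi)$. The values of $\psi$ are integral over $\theta_\pi(Z_L)$. Hence $\psi$ is $L$-valued if and only if $\theta_\pi(Z_L)=L$, if and only if $\pi$ is defined over $L$.
\end{lemma}

\begin{proof}
The representation $V=i_P(\tau\otimes L[M/M^1])$ is finitely generated, so $V^\flat$ is finite over $Z_L$. Multiplication by an element of $M/M^1$ on $V^\flat$ therefore satisfies a monic equation over $Z_L$. Specialize at $\psi$ and pass to $\pi^\flat$.
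\end{proof}

Fix a homomorphism $v:\Omega^*\to\mathbb R$ trivial on $L^*$. For an irreducible representation $\tau$ of $M$, composing $v$ with the character by which $\Lambda_M$ acts gives a vector $v(\tau)\in\fa_M^*$.

Let $\pi$ be a constituent of $i_P\tau$, with $\tau$ cuspidal, and let $\tau'$ be a cuspidal constituent of $r_{P'}\pi$. Then
\begin{equation}\label{eq:v}
v(\tau')\in W\,v(\tau).
\end{equation}
Indeed, by the geometric lemma $\tau'$ is a constituent of a representation of $M'$ induced from a conjugate $w\tau$. After an unramified twist of $M'$, we may assume that $\tau'$ is defined over $L$. Then $w\tau$ is too, by Lemma \ref{le:int}, and both vectors vanish.

So the dominant element $\mu(\pi)$ of $Wv(\tau)$ depends only on $\pi$. For any constituent $\tau'$ of $r_{P'}\pi$, the vector $v(\tau')$ is the orthogonal projection on $\fa_{M'}^*$ of an element of $W\mu(\pi)$.

\begin{lemma}\label{le:rank1}
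If $P$ is maximal, $\tau$ is irreducible cuspidal and $v(\tau)\notin\fa_G^*$, then $i_P\tau$ is irreducible.\footnote{This is a case of generic irreducibility, and the proof follows the method of \cite{Da05}.}
\end{lemma}

\begin{proof}
After a twist, $\Lambda_G$ acts by an $L$-valued character. By \eqref{eq:v}, $i_P\tau$ has no cuspidal constituent. Its Jacquet modules for the proper standard parabolic subgroups have total length $2$. If it is reducible, some constituent $\pi$ thus has a single non-zero such module $r_{P'}\pi=\tau'$, a conjugate of $\tau$. Choose $a\in\Lambda_{M'}$ strictly contracting the unipotent radical of $P'$. It acts on $\tau'$ by a scalar $t$ transcendental over $L$.

Let $U$ be a small congruence subgroup. By \cite{Be74}, the Hecke algebra of $(G,U)$ is a finite sum of spaces $hCh'$. Here $C$ is a commutative algebra generated by finitely many elements $[UbU]$, with $b\in\Lambda_{M_0}$ dominant. By Jacquet's lemma \cite[II.3]{V96}, the non-zero eigenvalues of $[UbU]$ on $\pi^U$ are, up to powers of $\sqrt q$, eigenvalues of $b$ on the Jacquet module of $\pi$ attached to $b$. They are therefore integral over $L[t]$.

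It follows that the Hecke algebra over $L[t]$ acts on $\pi^U$ through a finite $L[t]$-algebra. So $\theta_\pi(Z_L)$ is integral over $L[t]$. By Lemma \ref{le:int} so is $t^{-1}$, which is absurd.
\end{proof}

For $\mu$ dominant, let $P_\mu$ be the standard parabolic subgroup whose Levi subgroup $M_\mu$ has the roots orthogonal to $\mu$. For $X$ of finite length, let $r^\mu X$ be the direct summand of $r_{P_\mu}X$ whose constituents $\tau$ satisfy $v(\tau)=\mu$. Let $\cB_\mu$ be the category of finite length representations whose constituents $\pi$ satisfy $\mu(\pi)=\mu$.

\begin{proposition}\label{pro:etale}
The category of finite length representations of $G$ is the direct sum of the $\cB_\mu$. For $X\in\cB_\mu$, the natural map $X\to i_{P_\mu}r^\mu X$ is an isomorphism.
\end{proposition}

\begin{proof}
1) Let $\pi\in\cB_\mu$ be irreducible. We show that $r^\mu\pi\neq0$. Consider the constituents $\tau'$ of the $r_{P'}\pi$, where $P'$ is standard of the smallest semisimple rank for which $r_{P'}\pi\ne0$. They are cuspidal. Choose one for which the scalar product of $v(\tau')$ with the sum of the positive roots is maximal.

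Suppose that $\langle v(\tau'),\alpha\rangle<0$ for a simple root $\alpha$, and let $M''$ be generated by $M'$ and $\alpha$. Some constituent $\pi''$ of $r_{P''}\pi$ embeds in a representation induced from a cuspidal representation $\tau''$ of $M'$ with $v(\tau'')=v(\tau')$. By Lemma \ref{le:rank1} it is the whole induced representation. Its second Jacquet module has vector $w''v(\tau')$, where $w''$ is the longest element for $M''$. This contradicts maximality. So $v(\tau')=\mu$ and $r^\mu\pi\ne0$.

2) An element of $W\mu$ whose projection on $\fa_{M_\mu}^*$ is $\mu$ equals $\mu$, and the stabilizer of $\mu$ is the Weyl group of $M_\mu$. So for $X\in\cB_\mu$, only the closed cell contributes to $r^\mu i_{P_\mu}r^\mu X$ in the geometric lemma. The map $X\to i_{P_\mu}r^\mu X$ is thus a morphism of $\cB_\mu$ which $r^\mu$ turns into an isomorphism. It is an isomorphism by 1).

3) Let $\pi\in\cB_\mu$ and $\pi'\in\cB_{\mu'}$ be irreducible, with $\Ext^1(\pi,\pi')\neq0$. By 2) and adjunction, $r^{\mu'}\pi\neq0$. So $\|\mu'\|<\|\mu\|$ or $\mu'=\mu$. The same argument for the contragredients excludes the first case.
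\end{proof}

\section{The Cartan map}\label{S4}

\subsection{} Fix a prime $s\ne\ell$. For a small stable $\infty$-category $\mathcal C$, let $\KK_s(\mathcal C)$ be the $K(1)$-localization at $s$ of its non-connective $K$-theory spectrum. We need only the following properties.
\begin{enumerate}
\item[(K1)] $\KK_s$ is invariant under idempotent completion, takes Verdier quotients to cofibres, and is additive on exact triangles of functors. It vanishes on a direct sum if and only if it vanishes on each summand. The integer $\ell$ acts invertibly on it.
\item[(K2)] If $\mathcal C$ is linear over a field $L$, if $L'/L$ is finite Galois and $\KK_s(\mathcal C\otimes_LL')=0$, then $\KK_s(\mathcal C)=0$. This is Galois descent \cite[\S5]{CMNN20}, applied to the invariant $\mathcal D\mapsto\KK(\mathcal C\otimes_L\mathcal D)$.
\item[(K3)] For the category of perfect complexes over $k$ we have $\pi_0\KK_s=\ZZ_s$, and the class of a complex is its Euler characteristic \cite{Q72}.
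\end{enumerate}

Let $\mathcal A$ be a Serre subcategory of the finitely generated modules over a noetherian ring. We write $\cS(\mathcal A)$ for the quotient of $D^b(\mathcal A)$ by the complexes of finite projective dimension over that ring. Below, the ring is finite over its centre and $\mathcal A$ is defined by a condition on central supports. So $D^b(\mathcal A)$ is the full subcategory of complexes with homology in $\mathcal A$, by the Artin--Rees lemma.

\begin{theorem}\label{th:sing}
Let $L\supset k$ be a field, and $\mathcal A_0$ the category of finite dimensional $\cH_L$-modules. Then $\KK_s(\cS(\mathcal A_0))=0$.
\end{theorem}

\begin{proof}
We use induction on the semisimple $F$-rank, for all $L$ and $n$ at once. Let $Y\subset\Spec Z_L$ be the set of primes lying over a closed point of $\Spec L[\Lambda_G]$. Let $\mathcal A_Y\supset\mathcal A_0$ be the category of finitely generated modules supported in $Y$. We show that the map
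$$\iota:\KK_s(\cS(\mathcal A_0))\to\KK_s(\cS(\mathcal A_Y))$$
is zero, and then that it is an equivalence.

1) {\sl The map $\iota$ is zero.} The functors $C_i$ of \eqref{eq:res} send $\mathcal A_0$ to $\mathcal A_Y$. Their summands factor through the category $\mathcal A_\cF$ of finite dimensional representations of $\Delta=G_\cF/U_\cF$. Both $V\mapsto V^{U_\cF}$ and $\ind_{G_\cF}^G$ are exact and preserve projectives. By additivity, it suffices to show that $\KK_s(\cS(\mathcal A_\cF))=0$.

The group $\Delta/\Lambda_G$ is finite. By \cite[Theorem 35]{Se77} it has projective $k$-representations $Q,Q'$ with $[Q]-[Q']=\ell^a[1]$ for some $a$. For $X\in\mathcal A_\cF$, the modules $X\otimes Q$ and $X\otimes Q'$ are direct summands of modules induced from the lattice $\Lambda_G$. They have finite projective dimension. So $\ell^a$ acts by zero on $\KK_s(\cS(\mathcal A_\cF))$, which vanishes.

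2) {\sl Reduction to one point.} Filter $Y$ by dimension. Apply the localization theorem of Gabriel to finitely generated modules, and that of Thomason and Neeman \cite{Ne92} to perfect complexes. We see that $\iota$ is an equivalence provided that $\KK_s(\cS(\mathcal A_\eta))=0$ for each non-closed $\eta\in Y$. Here $\mathcal A_\eta$ is the category of finite length modules over the localization of $\cH_L$ at $\eta$.

Choose $t_1,\dots,t_j\in Z_L$ giving a transcendence basis over $L$ of the residue field of $\eta$, so that $j\geq1$. The field $L_1=L(t_1,\dots,t_j)$ lies in the local ring of $\eta$, and $\eta$ defines a closed point $x$ of $\Spec Z_{L_1}$. For an extension $L'/L_1$, let $\cB(L')$ be the category of finite dimensional $\cH_{L'}$-modules supported over $x$.

There are exact functors $\mathcal A_\eta\to\cB(L_1)\to\mathcal A_\eta$ whose composite is the identity. The second preserves finite projective dimension, because $\cH_{L_1}$ is flat over $\cH_L$. So does the first, because it sends $X$ to a complex quasi-isomorphic to the Koszul complex of $X\otimes_LL_1$ for the elements $t_i\otimes1-1\otimes t_i$. So it suffices to prove the vanishing for $\cB(L_1)$.

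It even suffices to prove it for $\cB(L')$, for one finite normal extension $L'/L_1$. For a Galois extension this follows from (K2). For a purely inseparable one, extension followed by restriction of scalars is multiplication by a power of $\ell$.

3) {\sl Reduction to Levi subgroups.} We apply Section \ref{S3} to the algebraic closures $L^{ac}\subset\Omega$ of $L$ and $L_1$. There are finitely many irreducible $\pi\in\cB(\Omega)$, and they satisfy $\theta_\pi(t_1)\notin L^{ac}$. By Lemma \ref{le:int}, the corresponding characters $\psi$ are not $L^{ac}$-valued. Choose $v$ injective on the subgroup of $\Omega^*/(L^{ac})^*$ generated by their values, which is free of finite rank. Then $\mu(\pi)\neq0$. As $\eta\in Y$, the vector $\mu(\pi)$ is orthogonal to $\fa_G^*$. Hence $M_{\mu(\pi)}\neq G$.

Take $L'$ so large that these $\pi$, and the central exponents of their Jacquet modules, are defined over $L'$. By Proposition \ref{pro:etale}, $\cB(L')$ is a finite direct sum of categories on each of which the identity is isomorphic to some $i_{P_\mu}r^\mu$. The functors $r^\mu$ and $i_{P_\mu}$ are exact, and they preserve finite projective dimension by \S\ref{ss:not}(b). So $\KK_s(\cS(\cB(L')))$ is a retract of the sum of the spectra of the theorem for the groups $M_\mu$, over $L'$ and at a large level. These vanish by induction.
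\end{proof}

\subsection{}\label{ss:compl} Let $\sigma\in\cR_k$ be irreducible. Let $E\subset\CC$ be a finite extension of $\QQ_\ell(\sqrt q)$, with ring of integers $\cO$ and residue field $k_E$. Let $\fm$ be the maximal ideal of $Z_\cO$ which kills $\sigma$. We take $E$ so large that all simple $\cH_\cO/\fm\cH_\cO$-modules are absolutely simple over $k_E$, and we shall enlarge it finitely many times. Let $\hat Z$ and $\hat\cH$ be the $\fm$-adic completions of $Z_\cO$ and $\cH_\cO$, and put $\cH'=\hat\cH[1/\ell]$.

\begin{corollary}\label{cor:cartan}
There is a homomorphism $\lambda_\sigma:G_0(\hat\cH\otimes k_E)\to\ZZ_s$ such that $\lambda_\sigma(Q)=\dim_k\Hom(Q,\sigma^\flat)$ for $Q$ projective.
\end{corollary}

\begin{proof}
Let $\mathcal D$ be the bounded derived category of finite dimensional right $\cH_k$-modules killed by a power of $\fm$, and $\mathcal P\subset\mathcal D$ the subcategory of perfect complexes. By Theorem \ref{th:sing}, $\KK_s(\mathcal P)\simeq\KK_s(\mathcal D)$. So the linear dual of $\sigma^\flat$ defines an element $\xi\in\pi_0\KK_s(\mathcal P)$.

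A finitely generated $\hat\cH\otimes k_E$-module $N$ gives a functor $X\mapsto X\otimes^{\mathbb L}_{\cH_{k_E}}N$ from $\mathcal P$ to perfect complexes over $k$. Let $\lambda_\sigma(N)\in\ZZ_s$ be the image of $\xi$ under this functor. It is additive in $N$ by (K1). If $N$ is projective, the functor extends to $\mathcal D$, and (K3) gives the formula.
\end{proof}

For a finitely generated $\hat\cH$-module $N$, put $\lambda_\sigma(N)=\lambda_\sigma(N\otimes^{\mathbb L}_\cO k_E)$. This vanishes when $N$ is a torsion $\cO$-module. So it defines a homomorphism
\begin{equation}\label{eq:lambda}
\lambda_\sigma:G_0(\cH')\to\ZZ_s.
\end{equation}

\section{The completed Hecke algebra in characteristic $0$}\label{S5}

We say that an irreducible $\pi\in\cR_\CC$ {\sl lies over $\fm$} if $\theta_\pi$ is integral and its reduction has kernel $\fm$. Then $\pi$ is integral, and $\pi^\flat$ is an $\cH'$-module.

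\begin{theorem}\label{th:zero}
Let $E$ be large enough, and let $\lambda:G_0(\cH')\to\ZZ_s$ be a homomorphism. There are finitely many irreducible $\pi_i$ lying over $\fm$, and $n_i\in\ZZ_s$, such that
$$\lambda(Q)=\sum_in_i\dim_\CC\Hom_{\cH'}(Q,\pi_i^\flat)$$
for all finitely generated projective $\cH'$-modules $Q$.
\end{theorem}

\subsection{Bundles of standard modules}
Consider the pairs $\fd=(M,\delta)$, where $\delta$ is an irreducible square-integrable representation of $M/\Lambda_M$ and $i_P\delta\in\cR_\CC$. There are finitely many up to conjugation and unramified twist \cite[VIII.1]{W03}, and we fix representatives.

Put $S=\CC[M/M^1]$, the ring of functions on the torus $\Psi$ of unramified characters of $M$. Let $\Gamma_0$ be the finite group of pairs $(w,\psi)\in N_G(M)/M\times\Psi$ such that $w\delta\simeq\delta\psi$. It acts on $\Psi$ by $\chi\mapsto\psi\cdot w\chi$. For each $P$ with Levi subgroup $M$, the $S$-module $I_P=i_P(\delta\otimes S)^\flat$ is free of finite rank. The centre acts on it through a finite homomorphism $Z_\CC\to S$.

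We normalize the rational intertwining operators of \cite[IV]{W03} as Langlands did \cite[\S4]{Ar89}. For a reduced root $\beta$ of $A_M$, Harish-Chandra's function $j_\beta$ is a rational function of one coordinate $z$, non-negative on the unit circle. It has a unique factorization
$$j_\beta(z)=c\prod(1-a_iz)^{m_i}\cdot c\prod(1-\bar a_iz^{-1})^{m_i},\qquad c>0,\quad 0<|a_i|\leq1,\quad m_i\in\ZZ.$$
We use the two factors to normalize the operators for $\beta$ and $-\beta$. The normalized operators are multiplicative, compatible with conjugation and with induction, and unitary at unitary $\chi$.

Through them we view all the $I_P$ as lattices in one vector space $I$ over the fraction field of $S$. For $(w,\psi)\in\Gamma_0$, choose a representative of $w$ in a special maximal compact subgroup, and an isomorphism $w\delta\simeq\delta\psi$. This gives a semilinear automorphism of $I$ which sends $I_P$ to $I_{wP}$. These automorphisms compose up to constants. So a finite central extension $\Gamma$ of $\Gamma_0$ acts on $I$, commuting with $\cH_\CC$.

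Call $P$ {\sl adapted} to $\chi$ if $\operatorname{Re}\chi$ lies in the closed positive chamber of $P$. We claim that there is a projective $S$-lattice $\cV=\cV_\fd\subset I$ which agrees with $I_P$ near $\chi$ whenever $P$ is adapted to $\chi$.

The operator across a wall $\beta$ is regular and invertible outside finitely many cosets of a subtorus of codimension $1$. On each of them, $\langle\operatorname{Re}\chi,\beta\rangle$ is a non-zero constant. Let $\Psi_P$ be the complement of those cosets on which that constant is negative, for the roots $\beta$ of $P$. It is Zariski open, and contains every $\chi$ to which $P$ is adapted. A minimal gallery from $P$ to $P'$ crosses only walls on which $P$ and $P'$ disagree. For these walls, all singular cosets are removed in $\Psi_P\cap\Psi_{P'}$. So $I_P=I_{P'}$ there, and the lattices glue.

The lattice $\cV$ is stable under $\cH_\CC$ and $\Gamma$.

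\subsection{A unipotent operator}
For an $\cH$-module $N$ and an $S\rtimes\Gamma$-module $X$, put
$$\Theta_\fd[N]=\sum_i(-1)^i[\Ext^i_\cH(\cV,N)],\qquad \Theta'_\fd[X]=[(\cV\otimes_SX)^\Gamma],\qquad\Phi=\sum_\fd\Theta'_\fd\Theta_\fd.$$

\begin{proposition}\label{pro:unip}
On the Grothendieck group of finite dimensional $\cH_\CC$-modules, $\Phi-1$ is locally nilpotent.
\end{proposition}

\begin{proof}
Let $\pi$ be the Langlands quotient of $i_{P_1}(\tau\nu)$, with $P_1$ standard, $\tau$ tempered, and $\nu=\nu(\pi)\in\fa_{M_1}^*$ strictly dominant. We show that $\Phi[\pi]-[\pi]$ is a combination of irreducible $\pi'$ with $\|\nu(\pi')\|<\|\nu\|$. This suffices, since $\Phi$ preserves $\theta_\pi$.

We first recall Langlands's lemma. Let $\mu$ be dominant, and suppose that $\mu$ is the real part of an exponent of $r_{\bar P_\mu}i_{\bar P_1}(\tau\nu)$. By the geometric lemma and Casselman's criterion, $\mu$ is the projection of some $w(\nu+\xi)$ with $\langle w\xi,\mu\rangle\leq0$. So $\|\mu\|^2\le\langle w\nu,\mu\rangle$, and either $\|\mu\|<\|\nu\|$, or $\mu=\nu$ and $w=1$. In particular the part of $r_{\bar P_1}\pi$ with real exponent $\nu$ is $\tau\nu$. Also, the constituents $\pi'\neq\pi$ of $i_{P_1}(\tau\nu)$ satisfy $\|\nu(\pi')\|<\|\nu\|$, and $\pi$ occurs once.

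The modules $\Ext^i(\cV_\fd,\pi^\flat)$ are finite dimensional, so $\Phi[\pi]$ is a sum of contributions indexed by $\fd$ and by $\Gamma$-orbits of points $\chi\in\Psi$. After conjugation we may assume that $\mu=\operatorname{Re}\chi$ is dominant, and that $P$ is standard and adapted to $\chi$. By second adjointness, the part of $\Ext^i(\cV,\pi^\flat)$ at $\chi$ is
$$X^i=\Ext^i_M(\delta\otimes S,r_{\bar P}\pi)_\chi.$$
By Langlands's lemma it vanishes unless $\|\mu\|<\|\nu\|$ or $\mu=\nu$. In the first case the contribution involves only constituents $\pi'$ of $i_P(\delta\chi)$, and these satisfy $\|\nu(\pi')\|\leq\|\mu\|$.

Suppose $\mu=\nu$, and write $\chi=\chi_0\nu$. Then $X^i=\Ext^i_M(\delta\otimes S,\tau_0)_{\chi_0}$, where $\tau_0$ is the part of $r_{\bar P\cap M_1}\tau$ with unitary exponents. The representation $\tau_0$ is tempered \cite[III.3]{W03}. Put $d=\dim A_M$. If $i$ is maximal with $X^i\neq0$, the Koszul complex shows that $\Ext^{i+d}_M(\delta\chi_0,\tau_0)\neq0$. But the extensions of a discrete series by a tempered representation vanish in degrees $>d$ (Meyer \cite{Me06}; see \cite[Theorems 2, 3]{OS13}). So $X^i=0$ for $i>0$.

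Let $\bar S$ be the quotient of $S$ by a large power of the ideal of $\chi_0$, and put $V=i_{P\cap M_1}^{M_1}(\delta\otimes\bar S)$. Then $X^0=\Hom_{M_1}(V,\tau)$. The stabilizer $\Gamma_\chi$ fixes $\nu$, so it acts by operators induced from $M_1$. The contribution of $\chi$ is therefore $i_{P_1}(\tau'\nu)$, where
$$\tau'=(V\otimes_{\bar S}\Hom_{M_1}(V,\tau))^{\Gamma_\chi}.$$

Let $U$ be a small compact open subgroup of $M_1$, and $J=\End_{\bar S}(V^U)^{\Gamma_\chi}$. By the Plancherel theorem \cite[VII.2.5, VIII.1.1]{W03}, the Schwartz algebra of $(M_1,U)$ maps onto the invariant smooth sections of the endomorphism bundle. Hence it maps onto their jets $J$. So does the Hecke algebra, which is dense in it. If $\tau$ occurs in $V$, then $\tau^U$ is a $J$-module and
$$\tau'^U=\Hom_J(\End_{\bar S}(V^U),\tau^U)^{\Gamma_\chi}=\Hom_J(J,\tau^U)=\tau^U.$$
Otherwise $\tau'=0$. By \cite[III.4.1]{W03}, $\tau$ occurs for exactly one $\fd$ and one orbit. So the terms with $\mu=\nu$ add up to $[i_{P_1}(\tau\nu)]$.
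\end{proof}

\subsection{Equivariant modules on discs}

\begin{lemma}\label{le:disc}
Let a finite group $\Gamma$ act on a split torus $\Psi$ over $\cO$, each element acting by an automorphism followed by a translation of finite order. Let $\hat S$ be the product of the completions of $\cO[\Psi]$ at a finite $\Gamma$-stable set of maximal ideals containing $\ell$, and put $S'=\hat S[1/\ell]$. If $E$ is large enough, every homomorphism $G_0(S'\rtimes\Gamma)\to\ZZ_s$ is a $\ZZ_s$-linear combination of forms
$$X\mapsto\sum_j(-1)^j\dim\Hom_H(\rho,\Tor_j^{S'}(X,E_\chi)).$$
Here $\chi$ is an $E$-point of $\Spec S'$, $H\subset\Gamma$ fixes $\chi$, and $\rho$ is a representation of $H$.
\end{lemma}

\begin{proof}
For $H\subset\Gamma$ put $B(H)=G_0(S'\rtimes H)\otimes\ZZ_s$. It is a module over the representation ring $R(H)$, taken with coefficients in $\ZZ_s$. By the projection formula and Brauer's induction theorem at the prime $s$, it suffices to treat groups $H=C\times H'$, where $C$ is a cyclic $\ell$-group and $|H'|$ is prime to $\ell$.

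Let $f\in R(C)$ be the characteristic function of the set of generators of $C$. If $C\neq1$, multiplication by $1-f$ is $\ell^{-1}$ times restriction to a subgroup of index $\ell$, followed by induction. By induction on $|C|$, we need only treat linear forms on $fB(H)$.

If $V$ is a representation of $H$ with $V^C=0$, then $\lambda_{-1}V=\sum(-1)^i\wedge^iV$ is invertible in $fR(H)$. Indeed its relevant values are products of numbers $1-\zeta$, with $\zeta$ a root of unity of order divisible by $\ell$, and these are units away from $\ell$.

The fixed locus of $C$ in the generic fibre of $\Psi$ is a finite disjoint union of torsion translates of a subtorus. So its fixed locus in $\Spec S'$ is a disjoint union of schemes $D_i=\Spec R_i[1/\ell]$, with $R_i$ a power series ring over $\cO$. Let $H_i=C\times H'_i$ be the stabilizer of $D_i$. As $|H'_i|$ is invertible in $\cO$, the action of $H'_i$ on $R_i$ is linearizable, so it fixes an $E$-point $\chi_i\in D_i$. Moreover $R_i\rtimes H'_i$ has finite global dimension, and its finitely generated projective modules have the form $R_i\otimes\rho$. So the $H_i$-equivariant $G_0$ of $D_i$ is spanned by the classes $[R_i[1/\ell]\otimes\rho]$.

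The ideal of the fixed locus is generated by a finite dimensional $H$-stable space $V$ with $V^C=0$. The Koszul complex shows that $(\lambda_{-1}V)B(H)$ consists of classes supported on the $D_i$. Let $i$ run over representatives of the $H$-orbits, and consider the maps
$$\bigoplus_ifR(H_i)\longrightarrow fB(H)\longrightarrow\bigoplus_ifR(H_i).$$
The first induces from the $D_i$, and we have just seen that it is surjective. The second takes derived fibres at the $\chi_i$. The composite is multiplication by $\lambda_{-1}$ of the conormal spaces, which is invertible. So the second map is bijective.
\end{proof}

\subsection{Proof of Theorem \ref{th:zero}}
The bundles $\cV_\fd$, with their actions, are defined over a finitely generated field $E_0\subset\CC$. We take $E\supset E_0$. Put $S'_\fd=E[\Psi]\otimes_{Z_\cO}\hat Z$.

Suppose $S'_\fd\neq0$. Then the constituents of some $i_P(\delta\chi)$ are integral, so $\delta\chi$ is integral by \S\ref{ss:not}(c). As $\delta$ is trivial on $\Lambda_M$, both $\chi$ and $\delta$ are integral. Apply \S\ref{ss:not}(a),(b) to a lattice in $\delta$ tensored with $\cO[\Psi]$. We find that $Z_\cO$ maps to $\cO[\Psi]$, and that this map is finite. So $S'_\fd$ is as in Lemma \ref{le:disc}.

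Since $\cH_E$ has finite global dimension, our formulas define maps
$$\Theta_\fd:G_0(\cH')\to G_0(S'_\fd\rtimes\Gamma),\qquad\Theta'_\fd:G_0(S'_\fd\rtimes\Gamma)\to G_0(\cH').$$
We claim that $\Phi$ is invertible on $G_0(\cH')$. The functors involved are $\hat Z$-linear and commute with localization. So $\Phi$ respects the finite filtration by dimension of support. It suffices to see that $\Phi-1$ is nilpotent on $G_0(\cH'\otimes_{\hat Z}\kappa)$, for each residue field $\kappa$ of $\hat Z[1/\ell]$. This group embeds in the Grothendieck group of finite dimensional $\cH_{\kappa^{ac}}$-modules, compatibly with $\Phi$. The field $\kappa^{ac}$ has the cardinality of $\CC$, so it is isomorphic to $\CC$ over $E_0$. Proposition \ref{pro:unip} proves the claim.

We can now write $\lambda=\sum_\fd(\lambda\Phi^{-1}\Theta'_\fd)\circ\Theta_\fd$, and apply Lemma \ref{le:disc} to each $\lambda\Phi^{-1}\Theta'_\fd$. For $Q$ projective, the value on $\Theta_\fd[Q]$ of one of the forms of that lemma is $\sum(-1)^{i+j}\dim X_{ij}\otimes_{\cH'}Q$, where
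$$X_{ij}=\Hom_H\big(\rho,\Tor_j^{S'_\fd}(\Ext^i_{\cH_E}(\cV,\cH'),E_\chi)\big).$$
This is a finite dimensional right $\cH'$-module, and $X_{ij}\otimes_{\cH'}Q$ is dual to $\Hom(Q,X_{ij}^*)$. The constituents of $X_{ij}^*\otimes_E\CC$ lie over $\fm$. \qed

\section{Lifting after inverting $\ell$}\label{S6}

\begin{theorem}\label{th:A}
For each irreducible $k$-representation $\sigma$ of $G$, there is $a\geq0$ such that $\ell^a[\sigma]$ lies in the image of $r_\ell$.
\end{theorem}

\begin{proof}
We use the notation of \S\ref{ss:compl}. Let $s\neq\ell$ be a prime. Apply Theorem \ref{th:zero} to \eqref{eq:lambda}, and put $y=\sum n_i[\pi_i]$. Then
\begin{equation}\label{eq:y}
\dim\Hom(N,y^\flat)=\lambda_\sigma(N)
\end{equation}
for each finitely generated $\hat\cH$-module $N$ such that $N[1/\ell]$ is projective.

Take for $N$ the projective cover of a simple $\hat\cH$-module. The left side is the multiplicity of that simple module in $r_\ell(y)$, and the right side is its multiplicity in $\sigma$. All constituents of the $r_\ell(\pi_i)$ are killed by $\fm$, so $r_\ell(y)=[\sigma]$. Thus the class of $\sigma$ in the cokernel of $r_\ell$ has finite order prime to $s$. This holds for every $s\neq\ell$.
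\end{proof}

We shall need lifts with an extra property. Put $\bar G=G/\Lambda_G$. The groups $\bar G_\cF=G_\cF/\Lambda_GU_\cF$ are finite. For a virtual representation $x$ of $\bar G$, let $x_\cF$ be the virtual representation $x^{U_\cF}$ of $\bar G_\cF$.

\begin{proposition}\label{pro:reg}
Let $e$ be a $\QQ$-linear combination of products of operators $i_Pr_P$. Let $z\in\Gr_k(\bar G)\otimes\QQ$ have its constituents in $\cR$. There is $u\in\Gr^{int}(\bar G)\otimes\QQ$, with constituents in $\cR$, such that $r_\ell(u)=z$ and the character of each $(eu)_\cF$ vanishes at the elements of order divisible by $\ell$.
\end{proposition}

\begin{proof}
We may assume that $z=[\sigma]$, and that $E$ splits the groups $\bar G_\cF$. The last condition says that $(eu)_\cF$ is orthogonal to the kernel of $r_\ell$ for $\bar G_\cF$. So we have to solve linear equations with rational coefficients, and a solution over $\QQ_s$ suffices.

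Let $\pi$ lie over $\fm$. Consider the unramified characters $\psi$ of $G$ with trivial reduction such that $\pi\psi^{-1}$ is trivial on $\Lambda_G$. Their number $c$ is the $\ell$-part of $[G:G^1\Lambda_G]$. Let $u$ be obtained from the element $y$ of \eqref{eq:y} by replacing each $\pi_i$ by the average of its twists $\pi_i\psi^{-1}$. Then $r_\ell(u)=[\sigma]$.

Let $N$ be a finitely generated $\cO\bar G$-module. The finitely generated $\hat\cH$-module $(N\otimes\cO[G/G^1])^\flat\otimes_{Z_\cO}\hat Z$ decomposes according to the $k$-characters of $G/G^1\Lambda_G$. Let $N^+$ be the summand for the trivial character. The functor $N\mapsto N^+$ is exact. If $N[1/\ell]$ is projective, so is $N^+[1/\ell]$, and \eqref{eq:y} gives
$$\dim\Hom_G(N,u)=c^{-1}\lambda_\sigma(N^+).$$
The right side depends only on the class of $N\otimes^{\mathbb L}k_E$ in the Grothendieck group of finitely generated $k_E\bar G$-modules.

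The functor $i_Pr_P$ has the left adjoint $i_{\bar P}r_P$, which is exact and preserves projectivity and finite generation. So $\dim\Hom_G(N,eu)$ also depends only on that class. Take $N=\ind_{G_\cF}^G\rho$, with $\rho$ a lattice in a representation of $\bar G_\cF$. We find that $\langle\rho,(eu)_\cF\rangle$ depends linearly on $r_\ell(\rho)$.
\end{proof}

\section{Lifting at good primes}\label{S7}

We say that a group has property (L) if $r_\ell\otimes\ZZ_{(\ell)}$ is surjective for it. By Theorem \ref{th:A}, we must prove (L) for $G$ under (H1)--(H3). We call a virtual representation {\sl induced} if it is a combination of representations induced from proper parabolic subgroups.

\subsection{Elliptic representations}
In this subsection we assume that $\ell$ is {\sl very good} for the relative root system $\Sigma$ of $G$. This means that $\ell$ is good, and does not divide $m$ if $\Sigma$ has a component $A_{m-1}$. We replace $BC_m$ by $B_m$. Then $\ell$ does not divide the index, in the weight lattice, of the span of any closed subsystem of full rank \cite[I.4]{SpSt70}.

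For sets $I,J$ of simple roots, let $m_J(I)$ be the number of fixed points of $W_I$ on $W/W_J$.

\begin{lemma}\label{le:weyl}
1) For $w\in N_G(M)/M$, the determinant of $1-w$ on $\fa_M^*/\fa_G^*$ is zero or prime to $\ell$.

2) For each proper $I$, there is a proper $J(I)$ such that $m_{J(I)}(I)$ is prime to $\ell$.\footnote{Congruences between these numbers are studied in \cite{APW02}.}
\end{lemma}

\begin{proof}
Let $Y$ be the coroot lattice. We first show that a subgroup of $W$ which fixes a non-zero vector of $Y/\ell Y$ fixes a non-zero vector of $Y$. It fixes a point $t$ of order $\ell$ in $(Y\otimes\mathbb R)/Y$. The stabilizer of $t$ is generated by the reflections in the roots vanishing at $t$. These roots form a closed subsystem, which cannot have full rank because $\ell$ is very good.

1) If $\ell$ divides the determinant, then $w$ fixes a non-zero vector of $Y^{W_M}/\ell\subset Y/\ell Y$. So the group generated by $W_M$ and $w$ fixes a non-zero vector of $Y$, and the determinant is zero.

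2) Consider the proper parabolic subgroups of $W$ which have, modulo $\ell$, as many fixed points as $W_I$ on every $W/W_{J'}$. Let $W_J$ be maximal among them, up to conjugation. Then $m_J(I)\equiv m_J(J)=[N_W(W_J):W_J]$ modulo $\ell$.

Suppose that some $w\in N_W(W_J)$ has order $\ell$ modulo $W_J$. It fixes a non-zero vector of $Y^{W_J}/\ell$. So the smallest parabolic subgroup containing $W_J$ and $w$ is proper. Its fixed points on $W/W_{J'}$ are those of $w$ on $(W/W_{J'})^{W_J}$, which contradicts maximality.
\end{proof}

\begin{lemma}\label{le:proj}
There is a $\ZZ_{(\ell)}$-linear combination $e$ of products of operators $i_Pr_P$ such that, over $\CC$ and over $k$, the operator $e$ kills the induced classes and $1-e$ takes its values in the induced classes. In particular $e^2=e$.
\end{lemma}

\begin{proof}
Put $T_J=i_{P_J}r_{P_J}$. Over $\CC$, let $\Gr^j$ be the span of the classes induced from the $P_I$ with $|I|\leq j$. By the geometric lemma and \cite[Lemma 5.4]{BDK86}, $T_J$ acts on the classes induced from $P_I$ by the scalar $m_J(I)$, modulo $\Gr^{|I|-1}$. Take for $e$ the product of the operators $1-m_{J(I)}(I)^{-1}T_{J(I)}$ over the proper $I$, the factors with larger $|I|$ acting first. The assertions over $k$ follow by reduction, using Theorem \ref{th:A} for the Levi subgroups.
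\end{proof}

For complex representations of $\bar G$ in $\cR$, put $\EP(x,y)=\sum(-1)^i\dim\Ext^i_{\bar G}(x,y)$. By \eqref{eq:res},
\begin{equation}\label{eq:EP}
\EP(x,y)=\sum_\cF(-1)^{\dim\cF}\langle x_\cF\otimes\epsilon_\cF,y_\cF\rangle.
\end{equation}
This symmetric form vanishes on the induced classes \cite[III.4]{SS97}. By the Langlands classification, every class is tempered modulo induced classes.

The irreducible tempered representations attached to a discrete series of $M$ correspond to the irreducible projective representations $\rho$, with a fixed cocycle, of an $R$-group $\mathfrak R\subset N_G(M)/M$. Opdam and Solleveld \cite[Theorems 2--4]{OS13} proved, for $F$ of any characteristic, that distinct families are orthogonal and that within a family
$$\EP(\pi_\rho,\pi_{\rho'})=\langle d\rho,\rho'\rangle_{\mathfrak R},\qquad d(w)=\det(1-w\mid\fa_M^*/\fa_G^*)\geq0.$$
(Their extension groups for $G$ are those for $\bar G$ tensored with the exterior algebra of $\fa_G^*$.) A virtual character supported where $d=0$ corresponds to a rational combination of induced classes \cite[\S2]{Ar93}. So $\EP$ is positive definite modulo the rational span of the induced classes.

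\begin{lemma}\label{le:EP}
Let $\varphi$ be a $\ZZ_{(\ell)}$-valued additive function on the finite length complex representations of $\bar G$ in $\cR$, vanishing on the induced classes. Then $\varphi=\EP(y,\cdot)$ for a class $y$ with coefficients in $\ZZ_{(\ell)}$.
\end{lemma}

\begin{proof}
On one tempered family, $\varphi=\langle\eta,\cdot\rangle_{\mathfrak R}$, where $\eta$ is a $\ZZ_{(\ell)}$-virtual projective character supported where $d\neq0$. The non-zero values of the virtual character $d$ are prime to $\ell$, by Lemma \ref{le:weyl}. So there is a polynomial $g$ over $\ZZ_{(\ell)}$ such that $d\,g(d)=1$ on that support. Take for $y$ the sum of the classes corresponding to the $g(d)\eta$. The sum is finite, because an element of $\Gamma_0$ with $d\neq0$ fixes only finitely many characters trivial on $\Lambda_G$.
\end{proof}

\begin{proposition}\label{pro:ell}
If $\ell$ is very good for $\Sigma$ and all proper Levi subgroups of $G$ have property (L), then so does $G$.
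\end{proposition}

\begin{proof}
Let $\sigma\in\cR_k$ be irreducible. Unramified characters lift, so we may assume that $\sigma$ is trivial on $\Lambda_G$. As $\sigma-e\sigma$ is induced, it suffices to lift $e\sigma$.

By Brauer's theorem, each $(e\sigma)_\cF$ is the reduction of a $\ZZ_{(\ell)}$-virtual representation $\tilde\sigma_\cF$ of $\bar G_\cF$. No compatibility between these lifts is required. Put
$$\varphi(x)=\sum_\cF(-1)^{\dim\cF}\langle\tilde\sigma_\cF\otimes\epsilon_\cF,(ex)_\cF\rangle.$$
By Lemma \ref{le:EP}, $\varphi=\EP(y,\cdot)$ for some $y$, and we may replace $y$ by $ey$. Over $\CC$, the operator $e$ preserves cuspidal supports, and different cuspidal supports are orthogonal for $\EP$. So we may discard the non-integral terms of $y$. Then $y=ey$ lies in $\Gr^{int}(\bar G)\otimes\ZZ_{(\ell)}$, and $\varphi(x)=\EP(y,x)$ for $x$ integral.

Put $z=e\sigma-r_\ell(y)$, so that $ez=z$. Applying $e$ to the lift of $z$ given by Proposition \ref{pro:reg}, we get $u=eu$ such that $r_\ell(u)=z$ and each $u_\cF$ vanishes off the $\ell$-regular elements. On the $\ell$-regular elements, $u_\cF$ agrees with $\tilde\sigma_\cF-y_\cF$, because both reduce to $z_\cF$. By \eqref{eq:EP},
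$$\EP(u,u)=\varphi(u)-\EP(y,u)=0.$$
So $u$ is a rational combination of induced classes, and $u=eu=0$. Hence $z=0$.
\end{proof}

\subsection{Change of group}
Proposition \ref{pro:ell} does not apply to Levi subgroups with a component $A_{m-1}$ such that $\ell\mid m$. To separate these components from the others, we compare groups with the same adjoint group, as in \cite{HV24}.

\begin{lemma}\label{le:central}
Let $C$ be a closed central subgroup of $G$. If $C\cap\underline G_{der}(F)$ has order prime to $\ell$, then (L) for $G$ implies (L) for $G/C$. If that intersection is trivial, the converse also holds.
\end{lemma}

\begin{proof}
A smooth character of $C$ which is trivial on $C\cap\underline G_{der}(F)$, with values in a divisible group, extends to $G$.

In a virtual lift of a representation trivial on $C$, we may discard the irreducible terms whose reduction is not trivial on $C$. On each remaining term, $C$ acts by a character with values in the principal units of $\QQ_\ell^{ac}$. It is trivial on $C\cap\underline G_{der}(F)$. Extend it to $G$ with values in the principal units, and twist by its inverse.

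For the converse, each irreducible $k$-representation of $G$ has a twist trivial on $C$, and $k$-characters lift.
\end{proof}

\begin{lemma}\label{le:torus}
Let $\underline T$ be an $F$-torus and $T_0\subset \underline T(F)$ an open subgroup of finite index. There is a surjection of tori $\underline T'\to\underline T$, whose kernel is a torus, which maps $\underline T'(F)$ onto $T_0$.
\end{lemma}

\begin{proof}
Let $X=X^*(\underline T)$. By Tate--Nakayama duality, $T_0$ is the annihilator of finitely many classes $c_1,\dots,c_j\in H^2(F,X)$. They come from a finite Galois group $\Delta$ which splits $\underline T$. If $I$ is the augmentation ideal of $\ZZ[\Delta]$, then $H^2(\Delta,X)=\Ext^1_\Delta(I,X)$. So the $c_i$ define an extension $0\to X\to X'\to I^{\oplus j}\to0$. The group $H^1(F,I)$ is cyclic, and the boundary maps send its generator to the $c_i$. So the $c_i$ generate the kernel of $H^2(F,X)\to H^2(F,X')$. Take $\underline T'$ with character lattice $X'$.
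\end{proof}

\begin{lemma}\label{le:GL}
Let $\ell$ be odd. Let $B$ be an open subgroup of $G=GL_m(D)$ which contains the centre and $SL_m(D)$, and has index prime to $\ell$. Then $B$ has property (L).
\end{lemma}

\begin{proof}
We lift $k$-characters by their Teichm\"uller lifts.

1) We first lift the supercuspidal $k$-representations $\rho$ compatibly with twisting. By \cite{MS14b} and \cite[\S6]{MS14a}, $\rho$ is compactly induced from an extended maximal simple type $(\mathbf J,\Lambda)$, which is unique up to conjugation. The quotient of $\mathbf J$ by its maximal compact subgroup $J$ is cyclic, and $\Lambda|_J=\kappa\otimes\tau$. Here $\kappa$ is a $\beta$-extension, and it lifts. The representation $\tau$ is a supercuspidal representation of the finite general linear group $J/J^1$.

Let $\gamma$ be the automorphism of $\QQ(\mu_\infty)$ which inverts the roots of unity of $\ell$-power order, and fixes those of order prime to $\ell$. We claim that $\Lambda$ has a unique lift with finite image whose character is fixed by $\gamma$.

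The lifts of $\kappa$ form a torsor under the characters of $J/J^1$ of $\ell$-power order. As $\ell$ is odd, exactly one is fixed by $\gamma$. The lifts of $\tau$ are the cuspidal representations with Green parameter $\theta\theta'$, where $\theta$ is a fixed regular character of order prime to $\ell$, and $\theta'$ has $\ell$-power order. Only $\theta'=1$ gives a fixed one. So $\Lambda|_J$ has a unique fixed lift, which is normalized by $\mathbf J$. Its extensions with finite image which lift $\Lambda$ form a torsor under $\mu_{\ell^\infty}$, and again exactly one is fixed. This proves the claim.

Inducing gives a lift $\tilde\rho$ of $\rho$. By uniqueness, $\rho\mapsto\tilde\rho$ commutes with twisting by characters.

2) By \cite[\S9]{MS14a}, the irreducible $k$-representations of $G$ are the $Z(\mathbf m)$, indexed by supercuspidal multisegments. The product $I(\mathbf m)$ of the representations attached to the segments of $\mathbf m$ contains $Z(\mathbf m)$ once. Its other constituents are {\sl lower}, for the order on the partitions attached to multisegments. This order is invariant under twisting. Moreover $Z([0,b]_{\tilde\rho})$ lifts $Z([0,b]_\rho)$.

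With 1), we obtain lifts $\tilde I(\mathbf m)$ whose classes depend on $\mathbf m$ compatibly with twisting. Put $\sigma=Z(\mathbf m)$. Let $\pi$ be the unique constituent of $\tilde I(\mathbf m)$ whose reduction contains $\sigma$. Then $r_\ell(\pi)$ is $\sigma$ plus lower terms, and $\pi$ and $\sigma$ are fixed by the same group $X$ of characters of $G/B$.

3) As $\sigma$ has multiplicity one in $r_\ell(\pi)$, the representation $\pi$ has a lattice $\mathcal L$ with cosocle $\sigma$, over a large enough $\cO$. It is unique up to scaling, so $\mathcal L\simeq\mathcal L\omega$ for $\omega\in X$. Hence $\End_B(\mathcal L)=\bigoplus_{\omega\in X}\Hom_G(\mathcal L,\mathcal L\omega)$ reduces onto $\End_B(\sigma)$.

Let $\sigma_1$ be an irreducible summand of $\sigma|_B$. Lift an idempotent with image $\sigma_1$. We get a summand of $\mathcal L|_B$ whose reduction is $\sigma_1$ plus constituents of restrictions of lower representations. We conclude by induction on the order.
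\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{ss:end}
The three conditions pass to a Levi subgroup $M$. This is clear for (H1). For (H2), the preimage of $\underline M$ in $\underline G_{sc}$ has simply connected derived group. For (H3), let $\underline M_1$ be the image of $\underline M$ in $\underline G_{ad}$. The cokernel of $M\to\underline M_1(F)$ embeds in that of $G\to\underline G_{ad}(F)$, which has finite exponent. And $\underline M_1(F)\to\underline M_{ad}(F)$ is surjective, because the centre of $\underline M_1$ is an induced torus.

We prove (L) by induction on the semisimple $F$-rank. For each $F$-simple factor of $\underline G_{ad}$, choose a central extension $\underline H_i$ by an induced torus, with simply connected derived group. For a factor of inner type $A$ over a finite extension of $F$, we choose $H_i=GL_m(D)$. Put $\underline H=\prod\underline H_i$. Call a subgroup of $H$, or of $H_i$, {\sl large} if it is open of index prime to $\ell$, and contains the centre and the points of the derived group.

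1) {\sl A large subgroup $B_i$ of $H_i$ has property (L).} In inner type $A$ this is Lemma \ref{le:GL}.

In the other cases, the relative root system is not of type $A_m$ with $m\geq2$, by the classification over local fields \cite{Ti79}. So $\ell$ is very good for it, by (H1). Let $\underline T=\underline H_i/\underline H_{i,der}$. Apply Lemma \ref{le:torus} to the image of $B_i$ in $\underline T(F)$, and put $\underline H'=\underline H_i\times_{\underline T}\underline T'$. This group is connected reductive, and $H'$ maps onto $B_i$. The kernel is central and meets the derived group trivially.

The group $\underline H'$ satisfies (H1)--(H3), so its proper Levi subgroups have property (L) by induction. Proposition \ref{pro:ell} gives (L) for $H'$, and Lemma \ref{le:central} gives it for $B_i$.

2) {\sl A large subgroup $B$ of $H$ has property (L).} Put $B^0=\prod(B\cap H_i)$. The group $B/B^0$ is abelian, of order prime to $\ell$. Artin's induction theorem reduces us to subgroups $B'\supset B^0$ with $B'/B^0$ cyclic. Clifford theory then reduces us to representations $\sigma$ of such a $B'$ which are irreducible on $B^0$.

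Write $\sigma|_{B^0}=\bigotimes\sigma_i$, and let $B_i$ be the projection of $B'$ to $H_i$. Then $B_i$ normalizes $\sigma_i$, and $B_i/(B\cap H_i)$ is cyclic. So $\sigma_i$ extends to $B_i$. After twisting these extensions by characters, $\sigma$ is the restriction to $B'$ of their tensor product. That product lifts over $\ZZ_{(\ell)}$ by 1), so $\sigma$ does.

3) Let $\underline G'=\underline G\times_{\underline G_{ad}}\underline H$. It is connected reductive, with derived group $\underline G_{sc}$. Let $B$ be the image of $G'$ in $H$. It contains the centre and $\underline G_{sc}(F)$, and $H/B$ is the cokernel in (H3).

The subgroup $B$ need not be open if $F$ has characteristic $p$. However, by \cite[Theorem 3.2, Proposition 3.3]{HV24}, each irreducible representation of $B$ extends to an open subgroup of finite index in $H$, and restriction to $B$ preserves finite length. That open subgroup is large by (H3). So $B$ has property (L) by 2).

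The kernel of $G'\to B$ meets $\underline G_{sc}(F)$ trivially, so $G'$ has property (L) by Lemma \ref{le:central}. Finally $G'\to G$ is surjective. Its kernel meets $\underline G_{sc}(F)$ in a group of order prime to $\ell$, by (H2). Lemma \ref{le:central} gives (L) for $G$. With Theorem \ref{th:A}, this shows that $r_\ell$ is surjective. \qed

\end{document}
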